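\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Weak turbulence in the nonrelativistic limit\\ of AdS perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schr\"odinger-Newton-Hooke (SNH) equation is the nonrelativistic limit of a self-gravitating massive scalar field in Anti-de Sitter (AdS) spacetime. In four spatial dimensions, its resonant system is known to have a three-dimensional invariant manifold on which the energy transfer is periodic and bounded. We prove that the dynamics off this manifold is weakly turbulent. We construct smooth spherically symmetric solutions in which a fraction of the energy, as close to one as desired, moves to modes that are higher by an arbitrarily large factor. The transfer follows an explicit asymptotic law, which we establish both for the resonant system and for the SNH equation itself. It follows that the zero solution of the SNH equation is stable in the Sobolev norm of order $s\ge0$ only if $s=0$ or $s=1$. For every $s>1$, there are data of arbitrarily small size $\delta$ that reach an arbitrarily large size $A$ in a time polynomial in $A/\delta$.
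\end{abstract}

\section{Introduction}

The conjectured instability of Anti-de Sitter (AdS) spacetime rests on a transfer of energy to short wavelengths which persists however small the perturbation is \cite{BR}. For scalar fields the evidence is numerical and perturbative, and much of it comes from the resonant approximation \cite{BMR}. There is a proof for massless Vlasov matter \cite{M}, and inflation of Sobolev norms has recently been proved for a model quasilinear wave equation on a fixed Schwarzschild-AdS background \cite{KM}.

Bizo\'n, Evnin and Ficek \cite{BEF} found a simpler setting which retains both confinement and self-gravitation. They showed that the nonrelativistic limit of the Einstein-massive-scalar system in AdS is a Hartree equation with a harmonic potential, the Schr\"odinger-Newton-Hooke (SNH) equation. In $d=4$ spatial dimensions its resonant system belongs to the solvable class of \cite{BBE}, and they integrated it on an invariant manifold of complex dimension three. On this manifold the energy spectrum is periodic in time and the transfer of energy is uniformly bounded. They proposed to look for turbulence in $d\ge7$, and left aside the rigorous comparison of the resonant system with the SNH equation. Later work has explained the invariant manifold in terms of a breathing mode \cite{E} and has studied the equation in higher dimensions \cite{F1,F2}. We are not aware of a proof of weak turbulence for the SNH equation in any dimension.

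More is known for other Schr\"odinger equations. For the cubic equation on the two-dimensional torus, growth of Sobolev norms from arbitrarily small to arbitrarily large values was proved in \cite{CKSTT}. Growth by a prescribed factor was obtained in polynomial time in \cite{GK} and in the presence of a potential in \cite{BGL}, and unbounded growth has recently been announced \cite{torus}. Cascades also occur in the cubic Szeg\H{o} equation and in other specially designed resonant systems \cite{GG,BG}. For harmonic traps there are upper bounds \cite{PTV}, while the examples of growth known to us involve either an external time-dependent potential \cite{FR,Ch} or a system of two coupled resonant equations \cite{ST}.

We prove here that the SNH equation is weakly turbulent in the very case where the exact solutions of \cite{BEF} live, that is, in spherical symmetry and for $d=4$. For each $\mu>0$ and each large $R$, we construct small smooth solutions whose energy is initially carried by modes $n\lesssim\lambda^2$, with $\lambda$ large. In the slow time $\tau$ of the resonant approximation, the fraction of the energy that has moved to modes $n\gtrsim R\lambda^2$ is
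\begin{equation}\label{law0}
\frac{2\mu}{1+2\mu}\,\sin^2\nu\tau+o(1),\qquad \nu\sim\frac14\sqrt{\frac{1+2\mu}{\pi}}\;R^{-3/2},\qquad R\to\infty .
\end{equation}
The precise statement is \eqref{law} below. Thus the periodic exchange of energy found in \cite{BEF} has a counterpart which involves almost all of the energy and spans an unbounded ratio of scales. Let $\|\cdot\|_s$ be the Sobolev norms of the harmonic oscillator. We deduce the following.

\begin{quote}
\emph{Let $s>0$, $s\ne1$, and $0<\delta\le1\le A$. The SNH equation in $d=4$ has a global, spherically symmetric, Schwartz class solution such that}
\begin{equation}\label{main}
\|u(0)\|_s\le\delta,\qquad \|u(t_*)\|_s\ge A
\end{equation}
\emph{for some $t_*>0$. If $s>1$, one can take $t_*\le C_s(A/\delta)^{(14s+1)/(s-1)}$.}
\end{quote}
The range of $s$ is optimal, since conservation of mass and energy gives stability for $s=0$ and $s=1$.

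Our solutions consist of a Gaussian core and a light shell. We follow the core with the conformal symmetry of the resonant system, and we keep the shell under control with the conservation laws, one adiabatic invariant and a convexity argument. Several of the tools are borrowed. A similar decomposition around a family of ground states was used in \cite{BHP} to prove orbital stability for the conformal flow, and wave packets modulated by the same group appear in \cite{FR,Ch}. The adiabatic invariant comes from one step of the usual normal form procedure. Sampling the solution once per period of the trap is in the spirit of \cite{CMS}.

The plan is as follows. Section~2 recalls the SNH model and fixes the notation. In section~3 we give a generating function for the interaction coefficients and estimate the error of the resonant approximation. Section~4 describes the motion of the core and the shell, and section~5 derives \eqref{law0} and \eqref{main}. We close with comments on what remains open. Two computations are placed in the appendices.

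\section{The SNH model}

With the trap frequency set to one, the radial SNH equation in $d=4$ is \cite{BEF}
\begin{equation}\label{SNH}
i\partial_tu=-\frac12\Delta_ru+\frac12r^2u-V[u]\,u,\qquad
V[u](r)=\int_0^\infty\frac{|u(r')|^2\,r'^3\,dr'}{\max\{r^2,r'^2\}},
\end{equation}
where $\Delta_r=\partial_r^2+\frac3r\partial_r$. We use the scalar product $\la f,g\ra=\int_0^\infty\bar fg\,r^3dr$, its norm $\|\cdot\|$, and the operators
\[
P=-\Delta_r,\qquad X=r^2,\qquad K=\tfrac14(P+X).
\]
The normal modes $e_n=\sqrt{2/(n+1)}\,L_n^{(1)}(r^2)e^{-r^2/2}$ form an orthonormal basis, with $Ke_n=(n+1)e_n$. For $f=\sum f_ne_n$ we set
\begin{equation}\label{norms}
\|f\|_s^2=\sum_{n\ge0}(n+1)^s|f_n|^2 .
\end{equation}
It is standard that for $s\ge 0$ this norm is equivalent to $\|P^{s/2}f\|+\|X^{s/2}f\|$.

Define $K_+e_n=\beta_ne_{n+1}$ with $\beta_n=\sqrt{(n+1)(n+2)}$, and let $K_-$ be the adjoint of $K_+$. The recurrence relation for Laguerre polynomials gives
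\begin{equation}\label{sl2}
P=2K+K_++K_-,\qquad X=2K-K_+-K_-,\qquad K_+-K_-=r\partial_r+2 .
\end{equation}
These operators represent $\mathfrak{sl}(2,\mathbb R)$. Together with constant phases, they generate a group $\mathcal G$ of unitary operators which contains the dilations
\[
(D_\lambda f)(r)=\lambda^2f(\lambda r).
\]
The orbit of $e_0$ under $\mathcal G$ consists of the normalized Gaussians $c\,e^{-br^2/2}$ with $\Re b>0$. To each $f$ we associate
\begin{equation}\label{charges}
N=\|f\|^2,\qquad E=\la f,Kf\ra,\qquad Z=\la f,K_+f\ra=\sum_n\beta_n\bar f_{n+1}f_n .
\end{equation}
The Cauchy-Schwarz inequality gives $|Z|\le E$. The triple $(E,\Re Z,\Im Z)$ transforms under $\mathcal G$ as a Lorentz vector. Hence $E^2-|Z|^2$ is invariant, and the operator
\begin{equation}\label{cov}
\mathcal C[f]=EK-\tfrac12\left(\bar ZK_++ZK_-\right)\quad\text{satisfies}\quad U\mathcal C[f]U^{-1}=\mathcal C[Uf],\quad U\in\mathcal G .
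\end{equation}

We shall need the small data theory for \eqref{SNH}. Regarding $u$ as a function on $\mathbb R^4$, we have $V[u]u=\mathcal N(u,u,u)$ with $\mathcal N(f,g,h)=(2\pi^2)^{-1}\left(|x|^{-2}*(\bar fg)\right)h$. On $[0,\pi]\times\mathbb R^4$, and without any symmetry assumption,
\begin{equation}\label{strich}
\|e^{-2itK}f\|_{L^3_{t,x}}\lesssim\|f\|_{L^2},\qquad
\|\mathcal N(f,g,h)\|_{L^1_tL^2_x}\lesssim\|f\|_{L^3_{t,x}}\|g\|_{L^3_{t,x}}\|h\|_{L^3_{t,x}} .
\end{equation}
The first bound is the Strichartz estimate for the oscillator with the admissible pair $(3,3)$; see \cite{C}. The second follows from H\"older's inequality, because convolution with $|x|^{-2}$ maps $L^{3/2}(\mathbb R^4)$ to $L^6(\mathbb R^4)$. For data of small mass, Duhamel's formula is therefore a contraction in $L^3_{t,x}$, and conservation of mass extends the solution to all times.

Conjugation by $e^{-2itK}$ turns $\nabla$ and $ix$ into real linear combinations of $\nabla$ and $ix$. Every such combination acts on $\mathcal N(f,g,h)$ by the Leibniz rule. Applying products of these operators, as in \cite{C}, one sees from \eqref{strich} that Schwartz data remain Schwartz. Finally, the energy $2E-\frac12\la u,V[u]u\ra$ is conserved, and Hardy's inequality gives $0\le\la u,V[u]u\ra\le4NE$. Thus $E(t)\le E(0)/(1-N)$, and the zero solution is stable for $s=0$ and $s=1$.

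\section{The resonant approximation}

For solutions of amplitude $\eps$, and in the slow time $\tau=-\eps^2t$, the resonant system of \cite{BEF} reads $i\dot\alpha=T(\alpha)$, where
\begin{equation}\label{T}
T(f)=\frac1\pi\int_0^\pi e^{2itK}\,V[e^{-2itK}f]\,e^{-2itK}f\,dt,\qquad
T_n(f)=\sum_{n+j=k+l}C_{njkl}\bar f_jf_kf_l .
\end{equation}
Here $C_{njkl}=\frac12(S_{njkl}+S_{njlk})$ and
\[
S_{njkl}=\int_0^\infty\!\!\int_0^\infty\frac{e_n(r)e_l(r)\,e_j(r')e_k(r')}{\max\{r^2,r'^2\}}\,r^3r'^3\,dr\,dr' .
\]
By \eqref{strich}, $\|T(f)\|\lesssim\|f\|^3$. We use one result of \cite{BEF} (section~4 and Appendix~B there, together with \cite{BBE}): the Hamiltonian $H=\frac12\la f,T(f)\ra$ Poisson-commutes with $N$, $E$ and $Z$. These quantities generate $\mathcal G$, so
\begin{equation}\label{equiv}
H(Uf)=H(f),\qquad T(Uf)=UT(f),\qquad U\in\mathcal G .
\end{equation}

Let $\tilde S_{njkl}=\sqrt{(n+1)(j+1)(k+1)(l+1)}\,S_{njkl}$. We show in Appendix~A that
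\begin{equation}\label{gen}
\sum_{n+j=k+l}\tilde S_{njkl}\,x^ny^jz^kw^l=\frac{1}{2\,[(1-xw)(1-yz)]^{3/2}\,[(1-xz)(1-yw)]^{1/2}} .
\end{equation}
Define
\[
\gamma_n=\frac1{4^n}\binom{2n}{n}\sim\frac1{\sqrt{\pi n}},\qquad \gamma_n-\gamma_{n+1}=\frac{\gamma_n}{2n+2}.
\]
This sequence is decreasing and convex. The Taylor coefficients of $(1-x)^{-1/2}$ and $(1-x)^{-3/2}$ are $\gamma_n$ and $(2n+1)\gamma_n$. Setting $y=0$ in \eqref{gen} therefore gives all the couplings to the lowest mode:
\begin{equation}\label{ckl}
c_{kl}\equiv C_{k+l,0,k,l}=\frac{\gamma_k\gamma_l}{2}\sqrt{\frac{k+l+1}{(k+1)(l+1)}} .
\end{equation}
In particular $C_{0000}=\frac12$ and $2C_{n0n0}=\gamma_n$. The frequencies of small oscillations about the stationary solution $e^{-i\tau/2}e_0$ are then $\Omega_n=\frac12-\gamma_n$. The zero frequency $\Omega_1$ is due to the symmetry $\mathcal G$. For $n,k,l\ge2$,
\begin{equation}\label{nonres}
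\Omega_n\ge\tfrac18,\qquad \Theta_{kl}\equiv\Omega_k+\Omega_l-\Omega_{k+l}\ge\Theta_{22}=\tfrac{3}{128},
\end{equation}
because convexity of $\gamma_n$ makes $\Theta_{kl}$ increasing in both indices. So there are no three-wave resonances among these oscillations.

Put $\|f\|_\gamma^2=\sum\gamma_n|f_n|^2$. Appendix~A also contains the proofs of the bounds
\begin{equation}\label{tri}
\sum_{k,l\ge2}c_{kl}\,|f_{k+l}|\,|g_k|\,|h_l|\lesssim\|f\|_\gamma\|g\|_\gamma\|h\|_\gamma,\qquad
\sup_n|T_n(f)|\lesssim\|f\|^2\|f\|_\gamma .
\end{equation}

We now compare the resonant system with \eqref{SNH}. Let $u(0)=f$ have small mass, and let $\mathcal D$ be either $\nabla$ or $ix$. By \eqref{strich}, the solution differs from $e^{-2itK}f$ by $O(\|f\|^3)$ in $L^3_{t,x}$. After applying $e^{-2itK}\mathcal De^{2itK}$ and the Leibniz rule, the difference is $O(\|f\|^2\|\mathcal Df\|)$. We insert this into Duhamel's formula and use $e^{2\pi iK}=1$ on radial functions, obtaining
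\begin{align}
\|\mathcal D(e^{2itK}u(t)-f)\|&\lesssim\|f\|^2\|\mathcal Df\|\qquad(0\le t\le\pi),\label{per1}\\
\|\mathcal D(u(\pi)-f-i\pi T(f))\|&\lesssim\|f\|^4\|\mathcal Df\| .\label{per2}
\end{align}
A dilation multiplies both sides of each inequality by the same factor, and it commutes with $T$. Suppose $\|u(0)\|=\eps$, choose any $\lambda>0$, and define
\begin{equation}\label{strobe}
\alpha(-k\pi\eps^2)=\eps^{-1}D_\lambda^{-1}u(k\pi),\qquad k\in\mathbb Z,
\end{equation}
with linear interpolation between these times. We have $4\|f\|_1^2=\|\nabla f\|^2+\|xf\|^2$. Over one step, $\alpha$ changes by $O(\eps^2\|\alpha\|_1)$ in this norm, and so does $T(\alpha)$ by \eqref{strich} and the Leibniz rule. Hence \eqref{per2} yields
\begin{equation}\label{pseudo}
i\dot\alpha=T(\alpha)+\varrho,\qquad\|\varrho\|_1\le C\eps^2\|\alpha\|_1,
\end{equation}
for all times, with $C$ independent of $\lambda$. We shall carry the error $\varrho$ through the analysis. This avoids the exponential loss that would come from comparing $\alpha$ with an exact resonant solution.

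\section{Energy transfer in the resonant system}

Fix $\mu>0$, $\tau_0>0$ and a nonzero real function $\chi\in C_c^\infty(-1,1)$. For a large integer $R$, consider the initial data
\begin{equation}\label{data}
\alpha^0=\sqrt{1-\mu/R}\;e_0+\xi^0,\qquad \xi^0_n=c_R\,(-1)^n\chi\!\left(\frac{n-R}{R^{3/4}}\right),
\end{equation}
where $c_R>0$ is fixed by $\|\xi^0\|^2=\mu/R$. From now on, implicit constants may depend on $\mu$, $\tau_0$, $\chi$ and $s$. The symbol $o(\cdot)$ refers to $R\to\infty$ and is uniform in all remaining parameters, including time.

The function $\xi^0$ is a light shell at rest far from the origin. Indeed, by \eqref{sl2} and $\beta_n=n+\frac32+O(1/n)$, the operator $P$ acts on a sequence $(-1)^ng(n)$ by replacing $g(n)$ with
\[
-(n+1)\left[g(n+1)-2g(n)+g(n-1)\right]-\tfrac12\left[g(n+1)-g(n-1)\right]+O(1/n)\,g(n\pm1),
\]
where the last coefficients are smooth on the scale $n$. If $g$ is a bump near $n=R$ which is smooth on the scale $R^{3/4}$, the result is a bump of the same kind, smaller by a factor $O(R^{-1/2})$. By iteration and interpolation, and from the support of $\xi^0_n$,
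\begin{equation}\label{shell}
\|P^{s/2}\xi^0\|\lesssim R^{-1/2},\qquad\|X^{s/2}\xi^0\|\lesssim R^{(s-1)/2}\qquad(s\ge0).
\end{equation}
For the data \eqref{data} we thus have
\begin{equation}\label{values}
N=1,\qquad E=1+\mu+o(1),\qquad\la\alpha^0,P\alpha^0\ra=2+o(1),\qquad Z=-\mu+o(1).
\end{equation}

The core shifts the frequency of the $n$th mode by $\gamma_n$. Neighboring modes of the shell should therefore dephase in a time of order $R^{3/2}$, setting the shell in motion. The effect on the core is of order one, and the following statement accounts for it. Set
\begin{equation}\label{sigma}
\kappa=\frac{\gamma_R}{4R},\qquad\nu=\kappa\sqrt{1+2\mu},\qquad\sigma(\tau)=\frac{2\mu}{1+2\mu}\sin^2\nu\tau .
\end{equation}

\begin{quote}
\emph{Let $\alpha(\tau)$ be a continuous, piecewise $C^1$ curve of radial Schwartz functions with $\alpha(0)=\alpha^0$ and $i\dot\alpha=T(\alpha)+\varrho$, where $\|\varrho\|_1\le R^{-4}\|\alpha\|_1$. Then for large $R$ and $|\tau|\le\tau_0R^{3/2}$ one can write $\alpha=a\varphi+\zeta$, where $a=1+o(1)$, $\varphi$ is a normalized Gaussian with $\|\varphi\|_s\lesssim1$ for every $s$, and}
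\begin{equation}\label{claim}
\|\zeta\|^2=\frac{\mu+o(1)}R,\quad\la\varphi,P\varphi\ra=2-2\sigma+o(1),\quad\la\zeta,P\zeta\ra=2\sigma+o(1).
\end{equation}
\end{quote}
The rest of this section is the proof. Only $\varrho$ contributes to the time derivatives of $N$, $E$, $Z$ and $H$, so each of these changes by $O(R^{-5/2})$ on the interval considered.

\paragraph{The frame of the core.}
We write
\begin{equation}\label{frame}
\alpha=Uv,\qquad v=ae_0+\xi,\qquad a>0,\qquad\xi_0=\xi_1=0,
\end{equation}
with $U(\tau)\in\mathcal G$ and $U(0)=1$. Since $K_+e_0=\sqrt2e_1$, the implicit function theorem lets us maintain $v_1=0$ as long as $\|\xi\|$ is small. The remaining freedom $U\mapsto Ue^{i\psi_1+i\psi_2K}$ is used to make $a$ positive and to remove the multiple of $K$ from $iU^{-1}\dot U$. Thus $iU^{-1}\dot U=\theta+wK_++\bar wK_-$ with $\theta$ real, and by \eqref{equiv}
\begin{equation}\label{veq}
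i\dot v=T(v)-(\theta+wK_++\bar wK_-)v+O(R^{-4}),
\end{equation}
where the error is measured in $\|\cdot\|$. We set $\varphi=Ue_0$, $\zeta=U\xi$, and
\[
M=\|\xi\|^2,\qquad\Gamma=\|\xi\|_\gamma^2,\qquad\Gamma_<=\sum_{n\le R/2}\gamma_n|\xi_n|^2 .
\]
Initially $M=\mu/R$ and $\Gamma=(1+o(1))\mu\gamma_R/R$. We work on the largest subinterval of $|\tau|\le\tau_0R^{3/2}$ around zero on which
\begin{equation}\label{boot}
M\le2\mu/R,\qquad\Gamma\le2\mu\gamma_R/R\lesssim R^{-3/2}.
\end{equation}

Introduce
\begin{equation}\label{BQ}
B=\sum_{k,l\ge2}c_{kl}\bar\xi_{k+l}\xi_k\xi_l,\qquad
Q_n=\sum_{k+l=n}c_{kl}\xi_k\xi_l+2\sum_{l\ge2}c_{nl}\bar\xi_l\xi_{n+l}.
\end{equation}
Expanding \eqref{T} in powers of $a$ gives
\[
T_0(v)=\tfrac12a^3+a\Gamma+B,\qquad T_n(v)=a^2\gamma_n\xi_n+aQ_n+T_n(\xi)\quad(n\ge1).
\]
By \eqref{tri} and \eqref{boot}, $|B|\lesssim R^{-9/4}$ and $|T_n(\xi)|\lesssim R^{-7/4}$. The component $n=0$ of \eqref{veq} yields
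\begin{equation}\label{adot}
\dot a=\Im B+O(R^{-4}),\qquad\tilde\theta\equiv\theta-\tfrac12a^2=O(R^{-3/2}).
\end{equation}
The component $n=1$ reads $\sqrt2\,aw+\sqrt6\,\xi_2\bar w=aQ_1+O(R^{-7/4})$. With \eqref{ckl}, this gives
\begin{equation}\label{w}
w=\frac14\sum_{n\ge2}\frac{\gamma_n}{n+1}\,\beta_n\bar\xi_n\xi_{n+1}+O(R^{-7/4})=O(R^{-3/2}).
\end{equation}
The components $n\ge2$ give, up to a sequence of $\ell^2$ norm $O(R^{-4})$,
\begin{equation}\label{xidot}
\dot\xi_n=i(a^2\Omega_n+\tilde\theta)\xi_n-iaQ_n-iT_n(\xi)+i(wK_+\xi+\bar wK_-\xi)_n .
\end{equation}

\paragraph{The shell stays near $n=R$ in this frame.}
By \eqref{nonres}, the term $\Im B$ in \eqref{adot} is oscillatory and can be removed by a cubic correction. Let
\begin{equation}\label{F}
F=\sum_{k,l\ge2}\frac{c_{kl}}{\Theta_{kl}}\,\bar\xi_{k+l}\xi_k\xi_l=O(R^{-9/4}).
\end{equation}
We prove in Appendix~B that, under \eqref{boot},
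\begin{equation}\label{adiab}
\left|\frac d{d\tau}\left(\frac{a^3}3+\Re F\right)\right|\lesssim R^{-3/2}\,\Gamma_<+R^{-25/8}.
\end{equation}
To use this we must bound $\Gamma_<$ in terms of $\eta(\tau)=R^{3/2}|a(\tau)-a(0)|$, and we do so with the conservation laws. We have
\[
N=a^2+M,\qquad2H=\tfrac12a^4+2a^2\Gamma+4a\Re B+\la\xi,T(\xi)\ra=\tfrac12a^4+2\Gamma+O(R^{-2}).
\]
It follows that
\begin{equation}\label{MG}
\left|M-\frac\mu R\right|+\left|\Gamma-\frac{\mu\gamma_R}R\right|\lesssim(\eta+o(1))R^{-3/2}.
\end{equation}
Since $\xi_0=\xi_1=0$, we also have $E[v]=a^2+E[\xi]$ and $Z[v]=Z[\xi]$. The invariance of $E^2-|Z|^2$ and \eqref{values} give
\[
a^4+2a^2E[\xi]+\left(E[\xi]^2-|Z[\xi]|^2\right)=1+2\mu+o(1).
\]
The term in parentheses is nonnegative, so
\begin{equation}\label{Exi}
E[\xi]\le\mu+o(1).
\end{equation}

Now subtract from the convex sequence $\gamma_n$ the line through its values at $R$ and $R+1$:
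\[
d_n=\gamma_n-\gamma_R+\frac{(n-R)\gamma_R}{2R+2}\ge0 .
\]
The function $x^{-1/2}-\frac32+\frac x2$ is positive for $x\neq1$, and it is comparable to $x^{-1/2}+x$ near zero and infinity. Since $\gamma_n\sim(\pi n)^{-1/2}$, for each fixed $h>0$ and large $R$ we obtain
\begin{equation}\label{dn}
d_n\ge c_h\left(\gamma_n+\gamma_R\,n/R\right)\qquad\text{if }|n-R|\ge hR,
\end{equation}
with $c_h>0$. On the other hand, \eqref{MG} and \eqref{Exi} show that
\begin{equation}\label{J}
J\equiv\sum_nd_n|\xi_n|^2=\Gamma-\frac32\gamma_RM+\frac{\gamma_R}{2R+2}E[\xi]\lesssim(\eta+o(1))R^{-3/2},
\end{equation}
because the leading terms add up to $(1-\frac32+\frac12)\mu\gamma_R/R=0$. Taking $h=\frac12$ in \eqref{dn} gives $\Gamma_<\lesssim J$. We can now integrate \eqref{adiab}:
\[
\eta(\tau)\lesssim o(1)+R^{-3/2}\left|\int_0^\tau\eta(\tau')\,d\tau'\right| .
\]
Gr\"onwall's inequality yields $\eta=o(1)$. By \eqref{MG}, both inequalities in \eqref{boot} are then strict, so they hold on the whole interval $|\tau|\le\tau_0R^{3/2}$. We have also obtained the first relation in \eqref{claim}, and
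\begin{equation}\label{Jsmall}
J=o(R^{-3/2}).
\end{equation}

\paragraph{The motion of the core.}
Replace $\gamma_n/(n+1)$ by $\gamma_R/R$ in \eqref{w}. For small $h$, the terms with $|n-R|\le2hR$ change the sum by $O(h\gamma_RM)=O(hR^{-3/2})$. By \eqref{dn}, the other terms change it by at most $C_hJ$. Since $h$ is arbitrary, \eqref{Jsmall} gives
\[
w=\kappa\,\overline{Z[v]}+o(R^{-3/2}).
\]
We have $i\dot\varphi=U(\theta+wK_+)e_0$ and $\overline{Z[v]}K_+e_0=2E[v]e_0-2\,\mathcal C[v]e_0$. Using \eqref{cov}, we find
\begin{equation}\label{phidot}
i\dot\varphi=\left(\theta+2\kappa E[v]\right)\varphi-2\kappa\,\mathcal C[\alpha]\varphi+o(R^{-3/2})
\end{equation}
in the norm $\|\cdot\|$.

The operators $U^{-1}KU$ and $U^{-1}PU$ map $e_0$ into the span of $e_0$ and $e_1$, which is orthogonal to $\xi$. Therefore
\begin{equation}\label{split}
E[\alpha]=a^2E[\varphi]+E[\zeta],\qquad\la\alpha,P\alpha\ra=a^2\la\varphi,P\varphi\ra+\la\zeta,P\zeta\ra .
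\end{equation}
In particular $E[\varphi]$ is bounded. For $\varphi=c\,e^{-br^2/2}$ one has $E[\varphi]=(1+|b|^2)/(2\Re b)$, so $b$ stays in a compact subset of the right half-plane and $\|\varphi\|_s\lesssim1$ for every $s$. By \eqref{values}, we may then replace $\mathcal C[\alpha]$ in \eqref{phidot} with
\[
(1+\mu)K+\tfrac\mu2(K_++K_-)=\tfrac14\left[(1+2\mu)P+X\right].
\]
This operator is self-adjoint, and the first term on the right of \eqref{phidot} only affects the phase. Up to a phase, Duhamel's formula thus gives
\begin{equation}\label{phi}
\varphi(\tau)=\exp\left(\tfrac i2\kappa\tau\left[(1+2\mu)P+X\right]\right)e_0+o(1).
\end{equation}
The error is small in $\|\cdot\|$, and by interpolation in every $\|\cdot\|_s$. The evolution \eqref{phi} is that of a harmonic oscillator of frequency $\nu$. It takes the momentum operator $p$ to $p\cos\nu\tau+(1+2\mu)^{-1/2}x\sin\nu\tau$. In the state $e_0$, both $P$ and $X$ have expectation value $2$ and the mixed term has expectation value zero. Hence
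\[
\la\varphi,P\varphi\ra=2\cos^2\nu\tau+\frac{2\sin^2\nu\tau}{1+2\mu}+o(1)=2-2\sigma+o(1).
\]
Finally, $\la\alpha,P\alpha\ra=2E+2\Re Z=2+o(1)$, so \eqref{split} gives the last relation in \eqref{claim}. This completes the proof.

\section{Instability of the zero solution}

The shell of section~4 exchanges kinetic energy with the core, but it occupies high modes from the start because of its large radius. A dilation suppresses the potential energy and turns this exchange into a transfer between scales. Let $u$ be the solution of the SNH equation with
\begin{equation}\label{udata}
u(0)=\eps D_\lambda\alpha^0,\qquad\lambda\ge R^{1/4},\qquad0<\eps\le R^{-3}.
\end{equation}
For large $R$, the curve \eqref{strobe} satisfies the assumptions of section~4, by \eqref{pseudo}. Everything below applies equally to the resonant system with data $D_\lambda\alpha^0$, in which case $\varrho=0$.

We have $D_\lambda^{-1}PD_\lambda=\lambda^2P$ and $D_\lambda^{-1}XD_\lambda=\lambda^{-2}X$. Thus $\|D_\lambda e_0\|_s$ is comparable to $\lambda^s$, with constants depending only on $s$, while \eqref{shell} gives
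\begin{equation}\label{init}
\|D_\lambda\xi^0\|_s\lesssim\lambda^sR^{-1/2}+\lambda^{-s}R^{(s-1)/2}\lesssim\lambda^sR^{-1/2}.
\end{equation}
Hence $\|u(0)\|_s$ is comparable to $\eps\lambda^s$. In every Sobolev norm, the data lie within a relative distance $O(R^{-1/2})$ of the Gaussian $\eps D_\lambda e_0$, which is a stationary state on the invariant manifold of \cite{BEF}.

We first prove the precise form of \eqref{law0}.
\begin{quote}
\emph{Let $n_R$ be any cutoff such that $n_R/\lambda^2\to\infty$ and $n_R/(R\lambda^2)\to0$. Then, uniformly for $0\le\eps^2t\le\tau_0R^{3/2}$,}
\begin{equation}\label{law}
\frac{\sum_{n>n_R}(n+1)|u_n(t)|^2}{\sum_{n\ge0}(n+1)|u_n(t)|^2}=\frac{2\mu}{1+2\mu}\sin^2(\nu\eps^2t)+o(1).
\end{equation}
\end{quote}
By \eqref{per1}, it is enough to consider $t\in\pi\mathbb Z$, where $u=\eps D_\lambda(a\varphi+\zeta)$. The expectation values of $X$ in $\alpha$ and $\varphi$ are bounded, so
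\begin{equation}\label{lab}
\|D_\lambda\alpha\|_1^2=\tfrac12\lambda^2(1+o(1)),\qquad\|D_\lambda\varphi\|_1^2=\tfrac12\lambda^2(1-\sigma+o(1)).
\end{equation}
Let $\Pi$ project on the modes $n\le n_R$. The shell has too little mass to store energy in these modes, and the core is too smooth to store energy outside them:
\[
\|\Pi D_\lambda\zeta\|_1^2\le(n_R+1)\|\zeta\|^2=o(\lambda^2),\qquad
\|(1-\Pi)D_\lambda\varphi\|_1^2\le\frac{\|D_\lambda\varphi\|_2^2}{n_R}\lesssim\frac{\lambda^4}{n_R}=o(\lambda^2).
\]
Therefore $\|\Pi D_\lambda\alpha\|_1^2=\frac12\lambda^2(1-\sigma+o(1))$, which proves \eqref{law}.

We turn to \eqref{main}. Take $\tau_0$ large enough, and choose $t_*\in\pi\mathbb Z$ with $\nu\eps^2t_*=\frac\pi2+o(1)$.

Let $s>1$. At time $t_*$, H\"older's inequality and \eqref{claim} give
\[
\|P^{s/2}\zeta\|\ge\|P^{1/2}\zeta\|^s\,\|\zeta\|^{1-s}\gtrsim R^{(s-1)/2},
\]
whereas $\|P^{s/2}\varphi\|\lesssim1$. It follows that
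\begin{equation}\label{growth}
\|u(t_*)\|_s\gtrsim\|P^{s/2}u(t_*)\|\gtrsim\eps\lambda^sR^{(s-1)/2}.
\end{equation}
The growth thus takes place already in the ordinary Sobolev norm, without spatial weights. Given $\delta$ and $A$, we choose
\[
\mu=1,\qquad R=\left\lceil C(A/\delta)^{2/(s-1)}\right\rceil,\qquad\lambda=R^3,\qquad\eps=c\,\delta R^{-3s},
\]
with $c$ small and then $C$ large, both depending only on $s$. The conditions in \eqref{udata} hold, and \eqref{init} and \eqref{growth} give \eqref{main}. The time needed is
\[
t_*\lesssim R^{3/2}\eps^{-2}\lesssim\delta^{-2}R^{6s+3/2}\lesssim(A/\delta)^{(14s+1)/(s-1)} .
\]

For $0<s<1$ we run the same solutions backwards. We apply the inequality $\|f\|_s\le\|f\|^{1-s}\|f\|_1^s$ to $D_\lambda\varphi$ and to $D_\lambda\zeta$. Using \eqref{claim} and \eqref{lab} at $t_*$, and \eqref{init} at $t=0$, we get
\[
\|u(t_*)\|_s\le\eps\lambda^s\left[(2+4\mu)^{-s/2}+o(1)\right],\qquad\|u(0)\|_s\ge\eps\lambda^s\left[c_s+o(1)\right],
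\]
where $c_s>0$ does not depend on $\mu$. Fix the product $\eps\lambda^s=2A/c_s$. Choose first $\mu$ and then $R$ so large that $\|u(t_*)\|_s\le\delta$ and $\|u(0)\|_s\ge A$, taking $\lambda$ large enough for \eqref{udata}. Then $\bar u(t_*-t)$ solves \eqref{SNH} and satisfies \eqref{main}.

\section{Longer times and other dimensions}

The growth we have found is arbitrarily large but finite. By \eqref{law}, the energy returns to the core after a slow time $\pi/\nu$, up to $o(1)$, and the cycle repeats any prescribed number of times. We do not know whether a single solution can have unbounded Sobolev norms. By section~2, small solutions in $d=4$ cannot form singularities in finite time, so there is no analog here of black hole formation.

The dimension $d=4$ entered through the explicit couplings \eqref{ckl} and, more importantly, through the symmetry \eqref{equiv}. The same symmetry that underlies the exact solutions of \cite{BEF} thus converts a slow dephasing of high modes into a turbulent transfer of energy. For $d\ne4$, dilations no longer map the Gaussian to other stationary states, and our argument does not apply. In particular, the question of singularity formation for $d\ge7$ is left open.

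\section*{Appendix A}

We derive \eqref{gen} and \eqref{tri}. In the variables $\rho=r^2$ and $\rho'=r'^2$,
\[
\tilde S_{njkl}=\int_0^\infty\!\!\int_0^\infty\min\{\rho,\rho'\}\,e^{-\rho-\rho'}L_n^{(1)}(\rho)L_l^{(1)}(\rho)L_j^{(1)}(\rho')L_k^{(1)}(\rho')\,d\rho\,d\rho' .
\]
We use $\sum_nx^nL_n^{(1)}(\rho)=(1-x)^{-2}e^{-x\rho/(1-x)}$ for each of the four indices, together with
\[
\int_0^\infty\!\!\int_0^\infty\min\{\rho,\rho'\}\,e^{-p\rho-q\rho'}d\rho\,d\rho'=\frac1{pq(p+q)},
\]
where $p=\frac{1-xw}{(1-x)(1-w)}$ and $q=\frac{1-yz}{(1-y)(1-z)}$. For small $x,y,z,w$, the sum over all indices is
\[
\sum\tilde S_{njkl}\,x^ny^jz^kw^l=\frac1{(1-xw)(1-yz)\left[2(1-xyzw)-b_1-b_2\right]},
\]
with $b_1=x+y-xy(z+w)$ and $b_2=z+w-zw(x+y)$. To select the terms with $n+j=k+l$, multiply $x,y$ by $e^{i\psi}$ and $z,w$ by $e^{-i\psi}$, and average over $\psi$. Only $b_1$ and $b_2$ change, by the factors $e^{i\psi}$ and $e^{-i\psi}$. The average of $(b_0-b_1e^{i\psi}-b_2e^{-i\psi})^{-1}$ is $(b_0^2-4b_1b_2)^{-1/2}$, and
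\[
(1-xyzw)^2-b_1b_2=(1-xz)(1-xw)(1-yz)(1-yw).
\]
This proves \eqref{gen}.

For $2\le k\le l$, formula \eqref{ckl} gives
\[
c_{kl}\lesssim k^{-1}l^{-1/2}\lesssim k^{-3/4}\left(\gamma_k\gamma_l\gamma_{k+l}\right)^{1/2}.
\]
Apply the Cauchy-Schwarz inequality first in $l$ and then in $k$, using $\sum k^{-3/2}<\infty$. Together with the symmetric case $l\le k$, this proves the first bound in \eqref{tri}.

For the second bound, we read off from \eqref{gen} that
\[
\tilde S_{njjn}=\frac12\sum_{m=0}^{\min\{n,j\}}(2n-2m+1)\gamma_{n-m}\,(2j-2m+1)\gamma_{j-m}\,\gamma_m^2 .
\]
The sequence $(2n+1)\gamma_n$ is increasing, so
\[
S_{njjn}\le2\gamma_n\gamma_j\sum_{m\le n}\gamma_m^2\lesssim\gamma_j\,\gamma_n\log(n+2)\lesssim\gamma_j .
\]
By \eqref{T}, $T_n(f)$ is an integral over $t$, $r$ and $r'$ with a positive kernel. The Cauchy-Schwarz inequality for this integral gives
\[
|T_n(f)|^2\le\Big(\sum_jS_{njjn}|f_j|^2\Big)\la f,T(f)\ra\lesssim\|f\|_\gamma^2\|f\|^4 .
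\]

\section*{Appendix B}

We prove \eqref{adiab} under the assumption \eqref{boot}. Let $f_{kl}=c_{kl}/\Theta_{kl}$ for $k,l\ge2$, and $f_{kl}=0$ otherwise. By \eqref{nonres}, $f_{kl}\lesssim c_{kl}$, so the first bound in \eqref{tri} applies to these coefficients.

Differentiate \eqref{F} using \eqref{xidot}. The terms $ia^2\Omega_n\xi_n$ contribute $ia^2B$ to $\dot F$. The real part of this is $-a^2\Im B$, which cancels $a^2\dot a$ up to $O(R^{-4})$, by \eqref{adot}. The term with $\tilde\theta$ contributes $O(R^{-15/4})$, and the error term in \eqref{xidot} contributes $O(R^{-4})$. Three terms remain.

\paragraph{The term $T(\xi)$.}
Splitting the sum at $n=\sqrt R$ and using \eqref{tri}, we get
\[
\|T(\xi)\|_\gamma^2\lesssim\sup_n|T_n(\xi)|^2\sum_{n\le\sqrt R}\gamma_n+R^{-1/4}\|T(\xi)\|^2\lesssim R^{1/4}M^2\Gamma+R^{-1/4}M^3\lesssim R^{-13/4}.
\]
The contribution to $\dot F$ is $O(\Gamma\|T(\xi)\|_\gamma)=O(R^{-25/8})$.

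\paragraph{The terms with $K_\pm$.}
After a shift of the summation indices, their contribution is
\[
iw\sum_{k,l\ge2}p_{kl}\,\bar\xi_{k+l+1}\xi_k\xi_l+i\bar w\sum_{k,l\ge2}q_{kl}\,\bar\xi_{k+l-1}\xi_k\xi_l,
\]
where
\begin{align*}
p_{kl}&=\beta_kf_{k+1,l}+\beta_lf_{k,l+1}-\beta_{k+l}f_{kl},\\
q_{kl}&=\beta_{k-1}f_{k-1,l}+\beta_{l-1}f_{k,l-1}-\beta_{k+l-1}f_{kl}.
\end{align*}
From \eqref{ckl}, \eqref{nonres} and $0\le\Theta_{k+1,l}-\Theta_{kl}\le\gamma_k/(2k+2)$, we have $f_{k\pm1,l}=f_{kl}(1+O(1/k))$, and likewise in $l$. For $k=2$ this trivially includes $f_{1l}=0$. Since $\beta_n=n+O(1)$, the parts linear in $k$ and $l$ cancel, and $|p_{kl}|+|q_{kl}|\lesssim c_{kl}$. A shift of the index by one is bounded in $\|\cdot\|_\gamma$. The contribution is therefore $O(|w|\Gamma^{3/2})=O(R^{-15/4})$.

\paragraph{The term $Q$.}
Let $\tilde Q_n$ be defined as $Q_n$ in \eqref{BQ}, with $f_{kl}$ in place of $c_{kl}$. The contribution to $\Re\dot F$ is
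\begin{equation}\label{QQ}
a\Im\sum_{n\ge2}\overline{\tilde Q_n}\,Q_n=a\Im\sum_{n\ge2}\overline{\left(\tilde Q_n-Q_n/\Omega_n\right)}\,Q_n,
\end{equation}
because $\sum|Q_n|^2/\Omega_n$ is real. Here
\begin{equation}\label{diff}
\tilde Q_n-\frac{Q_n}{\Omega_n}=\sum_{\substack{k+l=n\\k,l\ge2}}c_{kl}\left(\frac1{\Theta_{kl}}-\frac1{\Omega_n}\right)\xi_k\xi_l+2\sum_{l\ge2}c_{nl}\left(\frac1{\Theta_{nl}}-\frac1{\Omega_n}\right)\bar\xi_l\xi_{n+l}.
\end{equation}
Both differences in parentheses are bounded. The second is $O(\gamma_l)$, since $\Theta_{nl}-\Omega_n=\gamma_{n+l}-\gamma_l$. By duality, \eqref{tri} gives $\sum_{n\ge2}|Q_n|^2/\gamma_n\lesssim\Gamma^2$, and hence
\[
\sum_{n\ge2}\gamma_n|Q_n|^2\lesssim\Gamma^2,\qquad\sum_{n>R/4}\gamma_n|Q_n|^2\lesssim\gamma_R^2\,\Gamma^2 .
\]
We insert \eqref{diff} into \eqref{QQ} and apply \eqref{tri} with $Q$ as one of the three factors. The terms with $n>R/4$ are $O(\gamma_R\Gamma^2)$. The terms of the second sum in \eqref{diff} with $l>R/4$ are also $O(\gamma_R\Gamma^2)$, because of the factor $\gamma_l$. In all other terms both factors $\xi$ have indices at most $R/2$, so these terms are $O(\Gamma\,\Gamma_<)$. Altogether, \eqref{QQ} is $O(R^{-3/2}\Gamma_<+R^{-7/2})$.

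Adding the contributions proves \eqref{adiab}.

\end{document}
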